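\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\tr}{tr}

\title{Undecidability of the Erd\H os--Rademacher problem for general graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textbf{Overview.}
How few copies of a fixed graph $F$ can a large graph of given edge density have? For cliques, the asymptotic answer is an explicit function made of algebraic arcs, and for triangles even the exact minimum is known in almost the whole range. One would like a comparable answer for every $F$. This paper shows that no such answer can be computed from $F$. Just below edge density $3/4$, the minimum density of a single graph can encode the finite quotients of an arbitrary finitely presented group.

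\medskip
\noindent\textbf{Abstract.}
Let $g_F(\lambda)$ be the asymptotically smallest density of a graph $F$ in graphs of edge density $\lambda$. We prove that no algorithm can decide, given $F$ and a polynomial $P$ with rational coefficients, whether $g_F\ge P$ on $[0,1]$. This holds even for $4$-chromatic graphs $F$ of large girth. It strengthens the undecidability theorem of Hatami and Norine to inequalities that involve only one graph besides the edge. We also find a graph $F$ for which $g_F$ crosses a polynomial infinitely often near $3/4$.

\medskip
\noindent\textbf{Mathematics Subject Classification:} 05C35, 03D35, 20F10

\section{Introduction}

Let $g_F(n,e)$ be the least number of copies of $F$ in a graph with $n$ vertices and $e$ edges. The study of this function began with Rademacher and Erd\H os~\cite{Er}, who considered $F=K_3$. Its asymptotic version is
\[
g_F(\lambda):=\lim_{n\to\infty}\frac{|\mathrm{Aut}(F)|\,g_F(n,e)}{n^{v(F)}},\qquad\text{where } \frac{2e}{n^2}\to\lambda\in[0,1].
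\]
Razborov~\cite{Ra} determined $g_F(\lambda)$ for triangles, Nikiforov~\cite{Ni} for $K_4$, and Reiher~\cite{Re} for all cliques. Lov\'asz and Simonovits~\cite{LS} obtained exact results for cliques slightly above the Tur\'an numbers. Liu, Pikhurko and Staden~\cite{LPS} found $g_{K_3}(n,e)$ for large $n$ at all densities bounded away from $1$, and their concluding remarks point to the case of a general graph $F$.

For a general $F$, the set of $\lambda$ with $g_F(\lambda)=0$ is determined by the chromatic number~\cite{ES}. Colour-critical graphs are well understood just above their Tur\'an numbers~\cite{Mu,PY}. Bennett, Dudek, Lidick\'y and Pikhurko~\cite{BDLP} computed $g_{C_5}(1-1/k)$ for integer $k$, and Im, Kim and Yang~\cite{IKY} study Goodman-type bounds for longer odd cycles.

Many basic statements in the area say that $g_F$ lies above a polynomial $P$. Goodman's bound~\cite{Go} has $F=K_3$ and $P(\lambda)=2\lambda^2-\lambda$, while Sidorenko's inequality for $F$ has $P(\lambda)=\lambda^{e(F)}$. Let $t(F,G)$ be the probability that a random map $V(F)\to V(G)$ is a homomorphism. Blowing up $G$ shows that $g_F(t(K_2,G))\le t(F,G)$. Hence $g_F\ge P$ on $[0,1]$ if and only if
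\begin{equation}\label{eq:main}
t(F,G)\ge P\big(t(K_2,G)\big)\quad\text{for every graph }G.
\end{equation}
Our main result is that such statements cannot be tested.

\begin{theorem}\label{th:main}
There is no algorithm that takes a graph $F$ and a polynomial $P\in\mathbb Q[x]$ and decides whether $g_F(\lambda)\ge P(\lambda)$ for all $\lambda\in[0,1]$. For every fixed $g$, this remains true when $F$ is required to have chromatic number $4$ and girth at least $g$.
\end{theorem}

The closest earlier result is due to Hatami and Norine~\cite{HN}, who proved that the validity of $\sum_i c_i\,t(H_i,G)\ge0$ for all $G$ is undecidable. Their inequalities involve many graphs, with coefficients of both signs, and this freedom is what forces structure on $G$. Inequality~\eqref{eq:main} is a very special case of theirs: the only quantity to be minimised is the density of one graph, and the only constraint is the number of edges. We know of no earlier undecidability result in this setting.

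A false instance of~\eqref{eq:main} is refuted by a finite graph. If every true instance were provable, then a simultaneous search for a proof and for a counterexample would be a decision procedure. This gives the following.

\begin{corollary}
If ZFC is consistent, then there are $F$ and $P$ for which~\eqref{eq:main} is true but not provable in ZFC. Also, the order of a smallest counterexample to a false instance of~\eqref{eq:main} is not bounded by any computable function of $F$ and $P$.
\end{corollary}

For cliques, $g_F$ consists of finitely many algebraic arcs on each interval $[0,1-\delta]$. This too fails in general.

\begin{theorem}\label{th:osc}
There are a graph $F$ and a polynomial $P$ such that $g_F-P$ changes sign infinitely often in every interval $(3/4-\delta,3/4)$. In particular, $g_F$ is not semialgebraic on any such interval.
\end{theorem}

The source of undecidability is the following theorem; see also~\cite{BW}.

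\begin{theorem}[Slobodsko\u{\i}~\cite{Sl}]\label{th:Sl}
No algorithm decides, given a finite presentation of a group $\Gamma$ and a word $w$ in its generators, whether $w$ is trivial in every finite quotient of $\Gamma$.
\end{theorem}

Put $\lambda_N:=\frac34(1-1/N)$. Theorem~\ref{th:main} follows from Theorem~\ref{th:Sl} and parts (i) and (ii) of the next result. Theorem~\ref{th:osc} follows from parts (ii) and (iii), applied to the generator of a group of order $2$.

\begin{theorem}\label{th:strong}
Given a finite presentation of a group $\Gamma$, a word $w$ and an integer $g$, one can compute a $4$-chromatic graph $F$ of girth at least $g$ and a polynomial $P\in\mathbb Q[x]$ with the following properties.
\begin{itemize}
\item[(i)] If $w$ is trivial in every finite quotient of $\Gamma$, then $g_F\ge P$ on $[0,1]$.
\item[(ii)] Otherwise, $g_F(\lambda_N)<P(\lambda_N)$ for infinitely many integers $N$.
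\item[(iii)] In either case, $g_F(\lambda_{N+1/2})>P(\lambda_{N+1/2})$ for all large integers $N$.
\end{itemize}
\end{theorem}

\subsection{Organisation of the paper}
Section~\ref{s:not} fixes notation and Section~\ref{s:sketch} outlines the argument. Section~\ref{s:cov} translates groups into covers of $K_4$. Sections~\ref{s:count} and~\ref{s:force} construct the components of $F$. Section~\ref{s:round} turns approximate covers into exact ones. Theorem~\ref{th:strong} is proved in Section~\ref{s:proof}, and Section~\ref{s:rem} contains some remarks.

\section{Notation}\label{s:not}

We give $V(G)$ the uniform probability measure, and $|S|$ denotes the measure of a set $S$ of vertices or of ordered pairs. A kernel $Y:V(G)^2\to\mathbb R$ acts by $(Yf)(x)=\int Y(x,y)f(y)\,dy$. Products of kernels are operator products, and $\|\cdot\|$ is the $L^2$-norm of a function or kernel. We write $W$ for the adjacency kernel of $G$ and $J$ for the kernel that is identically $1$. Thus $t(C_m,G)=\tr W^m$.

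We always write the edge density as
\[
p:=t(K_2,G)=\tfrac34(1-\eps),
\]
and we assume $|\eps|\le1/100$ unless stated otherwise. For a $4$-colourable graph $H$, let
\[
t^*(H):=(1-\eps)^{e(H)}\,t(H,K_4),\qquad L(H):=\log\frac{t(H,G)}{t^*(H)}.
\]
The function $L$ is additive over disjoint unions.

Given a partition $A_1,\dots,A_4$ of $V(G)$, put $a_j:=|A_j|$, $d_j:=W\one_{A_j}$, $d:=W\one$ and
\[
h_j:=d_j-\tfrac43pa_j+\tfrac p3\one_{A_j},\qquad h:=(h_1,\dots,h_4).
\]
Let $|h(x)|$ be the Euclidean length of $h(x)$. We measure the imperfections of $G$ by
\[
\cB:=\sum_i\int_{A_i}d_i,\qquad \cV:=\|d-p\|^2,\qquad \cD:=\cB+\sum_i\big(a_i-\tfrac14\big)^2+\|h\|^2.
\]
Since $\sum_jh_j=d-p$, we have $\cV\le4\cD$. The equality $\cD=0$ means that the parts are equal and independent, and that each vertex misses exactly an $\eps$-fraction of every other part. A partition is \emph{max-cut} if it minimises $\cB$. In that case $d_i(x)\le d_j(x)$ for all $x\in A_i$ and all $j$.

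The letters $c$ and $C$ denote positive constants that may change from line to line. They never depend on $G$ or $\eps$, and neither do the constants in $O(\cdot)$. We use no compactness arguments. Every constant, and every threshold implicit in ``sufficiently small'' or $o(1)$, can be computed from the parameters on which it depends.

We need two standard facts. First, $t(K_4,G)\ge p(2p-1)(3p-2)$ by the Moon--Moser inequality~\cite{MM,LS}. Blowing up the vertices of $K_4$ one at a time and applying Jensen's inequality gives
\begin{equation}\label{eq:pos}
t(K_4,G)\ge\tfrac1{20},\qquad t(H,G)\ge20^{-v(H)^4}\ \text{ for every $4$-colourable $H$.}
\end{equation}
Second, every symmetric kernel $Y\ge0$ satisfies
\begin{equation}\label{eq:walk}
\langle\one,Y^j\one\rangle\le\int(Y\one)^j .
\end{equation}
Indeed, the left side is $\int Y$ times the expected product of the degrees of $j-1$ consecutive points of the stationary random walk, so H\"older's inequality applies.

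\section{Sketch of the proof of Theorem~\ref{th:strong}}\label{s:sketch}

The graph $F$ is a disjoint union of components of two kinds.

\medskip\noindent\emph{1. Forcing (Section~\ref{s:force}).}
Many copies of a graph $F_0$ of very large girth force $\cD$ to be tiny. So $G$ is essentially a balanced complete $4$-partite graph from which an $\eps$-regular graph $E$ has been removed. Because of its girth, $F_0$ hardly notices the finer structure of $E$.

\medskip\noindent\emph{2. Cycles (Section~\ref{s:count}).}
For a closed walk $u$ of length $s$ in $K_4$, we build a uniquely $4$-colourable graph $H_u$ whose only short cycle is coloured according to $u$. The cycles of $E$ with colour pattern $u$ change the density of $H_u$ by a term of order $\eps^{s-1}$ and of sign $(-1)^s$. So odd walks reward such cycles and even walks penalise them. This is how both signs arise from a single subgraph count.

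\medskip\noindent\emph{3. Covers (Sections~\ref{s:cov} and~\ref{s:round}).}
The relators of $\Gamma$ become odd walks. Their reward is largest when $E$ is a blow-up of a $(1/\eps)$-sheeted cover of $K_4$ in which all these walks lift to closed walks. The word $w$ becomes a slightly longer even walk. Its penalty can be avoided exactly when $w$ survives in a finite quotient.

\section{Covers of $K_4$}\label{s:cov}

A \emph{cover} is a finite graph with non-empty independent classes labelled $1,\dots,4$, in which every vertex has exactly one neighbour in each other class. The classes have a common size, the number of \emph{sheets}. A closed walk $u$ in $K_4$ \emph{closes} in a cover if all its lifts are closed. This property is not affected by shifting $u$ cyclically or by inserting a step followed by its reverse.

The group $S_4$ acts on closed walks by permuting the colours. Subgraph counts cannot distinguish the colours, so we have to impose whole orbits. For a set $\cR$ of closed walks, an \emph{$\cR$-cover} is a cover in which $\sigma u$ closes for all $u\in\cR$ and $\sigma\in S_4$.

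\begin{proposition}\label{p:group}
From $\Gamma$, $w$ and $g$ one can compute an odd integer $\ell\ge\max\{g,7\}$, a non-empty finite set $\cR$ of closed walks of length $\ell$, and a closed walk $u_0$ of length $\ell+3$, such that every walk in $\cR$ has three consecutive terms of the form $j,i,j$ and the following hold.
\begin{itemize}
\item[(i)] If $w$ is trivial in every finite quotient of $\Gamma$, then $u_0$ closes in every $\cR$-cover.
\item[(ii)] Otherwise, there is an $\cR$-cover in which no lift of $u_0$ is closed.
\end{itemize}
\end{proposition}

\begin{proof}
Let $x_1,\dots,x_n$ be the generators. Fix $M\equiv1\pmod6$ with $M>2^{3n+1}$. Put $j_{is}:=2^{3(i-1)+s}$ for $i\in[n]$ and $s\in[3]$, and let $I$ be the set of these numbers. The sum modulo $M$ of two elements of $I$ determines the two elements up to order. Define closed walks based at $1$ by
\[
\alpha:=(1231)^3,\quad\beta:=(1341)^M,\quad\gamma:=(1231)^{3M},\quad
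y_i:=\Big(\prod_{s=1}^3\alpha^{j_{is}}\beta\alpha^{-j_{is}}\Big)^3 .
\]
Let $\cR$ consist of $\gamma$ and the walks $r(y_1,\dots,y_n)$, where $r$ runs over the relators. Let $u_0:=w(y_1,\dots,y_n)$. The length of $\gamma$ is odd. By appending $\gamma$ where necessary and then inserting steps followed by their reverses, we obtain the required lengths and consecutive terms. These changes have no effect on a cover in which all $\sigma\gamma$ close.

In an $\cR$-cover, closed walks based at $1$ permute the first class, and $x_i\mapsto y_i$ defines a homomorphism from $\Gamma$ to a finite symmetric group. This proves (i).

For (ii), take a finite quotient of $\Gamma$ in which $w$ is non-trivial. Let $g_i$ be the image of $x_i$ and let $n_i$ be its order. Let $\omega$ be a primitive cube root of unity. In the finite group of maps $z\mapsto\omega^kz+c$ of $\mathbb Z[\omega]/(3n_i)$, take
\[
f_{i1}:z\mapsto\omega z,\qquad f_{i2}:z\mapsto\omega z+1,\qquad f_{i3}:=(f_{i2}f_{i1})^{-1}.
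\]
All three maps have multiplier $\omega$, and any map with multiplier $\omega$ or $\omega^2$ has trivial cube. The product $f_{i1}f_{i2}f_{i3}$ is a commutator, and it is a translation by a unit multiple of $1-\omega$. Hence:
\begin{itemize}
\item[(a)] $(f_{i1}f_{i2}f_{i3})^3$ has order $n_i$, while $f_{i1}^{-1}f_{i2}^{-1}f_{i3}^{-1}=1$;
\item[(b)] the elements $f_{is}$, $f_{is}f_{is'}$ and $f_{is}^{-1}f_{is'}^{-1}$ have trivial cubes.
\end{itemize}
Let these $n$ groups and the quotient of $\Gamma$ all act freely, on the right, on one finite set $\Omega$. Two permutations of $\Omega$ whose cycles all have length $n_i$ are conjugate. So, after conjugating the actions, we may assume that $(f_{i1}f_{i2}f_{i3})^3=g_i$ for every $i$.

For $z\in\mathbb Z_M$, let $f(z):=f_{is}$ if $z=j_{is}$, and $f(z):=1$ if $z\notin I$. Define permutations of $\mathbb Z_M\times\Omega$ by
\[
a:(z,x)\mapsto(z+1,x),\qquad b:(z,x)\mapsto(z,xf(z)).
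\]
Then $a^M=b^3=1$, and $a^jba^{-j}$ acts on $\{z\}\times\Omega$ as $f(z+j)$. We evaluate the word $y_i$ on $\{z\}\times\Omega$ for various values of $(\alpha,\beta)$.
\begin{itemize}
\item For $(a,b^{\pm1})$ and $z\ne0$, at most one of the three numbers $z+j_{is}$ lies in $I$, so the value is $1$ by (b). For $z=0$, the value is $g_i$ for $(a,b)$ and $1$ for $(a,b^{-1})$.
\item For $(a^{-1},b^{\pm1})$, suppose that $z-j_{is}$ and $z-j_{is'}$ lie in $I$, where $s\neq s'$. Then they equal $j_{is'}$ and $j_{is}$ respectively, and the third number does not lie in $I$. So the value is always $1$ by (b).
\item If $\alpha$ has value $1$ and $\beta$ has value $b^{\pm1}$, or if $\beta$ has value $1$, then $y_i$ has value $1$.
\end{itemize}
Thus every relator evaluates to $1$ in all these cases, while $w$ does not evaluate to $1$ for $(a,b)$.

Let $a_0$ be the power of $a$ with $a_0^3=a$. Form the cover on $[4]\times\langle a,b\rangle$ that joins $(1,x)$ to $(2,xa_0)$, joins $(3,x)$ to $(4,xb)$, and joins $(i,x)$ to $(j,x)$ for the other four pairs $ij$. A closed walk acts by right multiplication by an element of $\langle a,b\rangle$, so either all or none of its lifts are closed. Every triangle of $K_4$ contains exactly one of the edges $12$ and $34$, and so acts as $a_0^{\pm1}$ or $b^{\pm1}$. Therefore $\sigma\gamma$ acts as $1$, the walk $\sigma\alpha$ acts as $a^{\pm1}$ or $1$, and $\sigma\beta$ acts as $b^{\pm1}$ or $1$. For the identity $\sigma$ we get $(a,b)$. This is the required $\cR$-cover.
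\end{proof}

\section{Counting in graphs close to the Tur\'an graph}\label{s:count}

In this section the partition is arbitrary subject to $\cD\le1/400$, so that every $a_j\ge1/5$. Let $E:=1-W$ on pairs from different parts, and $E:=0$ elsewhere. For $x\notin A_j$, the mean of $E(x,\cdot)$ over $A_j$ is
\begin{equation}\label{eq:ej}
e_j(x):=1-d_j(x)/a_j=\eps-h_j(x)/a_j.
\end{equation}
When $\eps>0$, we scale $E$ down by setting
\[
E'(x,y):=\frac{E(x,y)}{\max\{1,\ e_j(x)/\eps,\ e_i(y)/\eps\}}\qquad(x\in A_i,\ y\in A_j,\ i\neq j).
\]
The kernel $E'$ is symmetric, and the mean of $E'(x,\cdot)$ over any other part is at most $\eps$.

For a kernel $Y$ and a closed walk $u=(c_1,\dots,c_s)$, let $Y[u]$ be the expectation of $Y(x_1,x_2)\cdots Y(x_s,x_1)$, where the $x_k\in A_{c_k}$ are independent and uniform. Define
\[
f(u):=\eps^{1-s}E'[u]\in[0,1],\qquad\bar f(u):=\frac1{24}\sum_{\sigma\in S_4}f(\sigma u).
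\]
If $E$ is a cover with $1/\eps$ sheets, then $f(u)$ is the proportion of lifts of $u$ that are closed.

For $\phi:V(H)\to[4]$, let $t_\phi$ be the probability that a random map $V(H)\to V(G)$ is a homomorphism sending each vertex $z$ into $A_{\phi(z)}$. Thus $t(H,G)=\sum_\phi t_\phi$, and $0\le t_\phi\le\cB$ if $\phi$ is not a proper colouring.

\begin{lemma}\label{l:exp}
Let $\phi$ be a proper $4$-colouring of $H$, and define $X$ by
\[
\frac1{24}\sum_{\sigma\in S_4}t_{\sigma\phi}=4^{-v(H)}(1-\eps)^{e(H)}(1+X).
\]
The following hold, with constants depending on $H$.
\begin{itemize}
\item[(i)] If $H$ is a forest, then $X=O(\cD)$. If $H$ has girth at least $s$, then $X=O(\cD+|\eps|^{s-1})$.
\item[(ii)] Suppose that $\eps>0$, that $H$ has a cycle of length $s$ whose colours form the walk $u$, and that all other cycles of $H$ have length at least $m>s$. Then
\[
X=(-1)^s\,\frac{\eps^{s-1}\big(\bar f(u)-\eps\big)}{(1-\eps)^s}+O\big(\cD+\eps^{2s-4}+\eps^{m-1}\big).
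\]
\end{itemize}
\end{lemma}

\begin{proof}
On pairs from different parts put $\Delta:=E-\eps$, so that $W=(1-\eps)-\Delta$ there, and put $\Delta:=0$ elsewhere. Place each vertex $z$ of $H$ independently and uniformly in $A_{\sigma\phi(z)}$. For $K\subseteq E(H)$, let $\Delta_K$ be the expected product of $\Delta$ over $K$. Then
\begin{equation}\label{eq:expand}
t_{\sigma\phi}=\prod_za_{\sigma\phi(z)}\cdot\sum_{K\subseteq E(H)}(-1)^{|K|}(1-\eps)^{e(H)-|K|}\Delta_K.
\end{equation}
By~\eqref{eq:ej}, integrating out a leaf of $K$ with neighbour $x$ gives a factor $O(|h(x)|)$. The degree of $x$ in $E$ or $|\Delta|$ is $O(|\eps|+|h(x)|)$. So, by~\eqref{eq:walk}, the expected product of $E$ or of $|\Delta|$ along a path with $j\ge2$ edges is
\begin{equation}\label{eq:path}
O(|\eps|^j+\cD).
\end{equation}
We now bound $\Delta_K$ for non-empty $K$, assuming that $H$ has girth at least $s$.

(a) If $K$ is one edge, then $\Delta_K$ is the mean $\bar\Delta_{ij}=O(\sqrt\cD)$ of $\Delta$ over some $A_i\times A_j$. We have
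\[
\sum_{i\ne j}a_ia_j\bar\Delta_{ij}=(1-\eps)\Big(1-\sum_ia_i^2\Big)-(p-\cB)=O(\cD)
\]
and $a_ia_j=1/16+O(\sqrt\cD)$. So the average of $\Delta_K$ over $\sigma$ is $O(\cD)$.

(b) If $K$ is a forest with at least two edges, then it has two non-adjacent leaves. Integrating them out and using the Cauchy--Schwarz inequality gives $\Delta_K=O(\cD)$.

(c) If $K$ contains a cycle of length at least $j$, then $\Delta_K=O(|\eps|^{j-1}+\cD)$ by~\eqref{eq:path}.

(d) Suppose that $K$ has both a cycle and a leaf, and let $x$ be the neighbour of the leaf. After deleting the leaf, we can find a path with $s-1$ edges that starts at $x$ or lies in a component not containing $x$. The Cauchy--Schwarz inequality and~\eqref{eq:path} give
\[
\Delta_K=O\big(\sqrt\cD\sqrt{\eps^{2s-2}+\cD}\big)=O(\cD+\eps^{2s-2}).
\]

The product in~\eqref{eq:expand} equals $4^{-v(H)}+O(\sqrt\cD)$, and its average over $\sigma$ is $4^{-v(H)}+O(\cD)$. The sum in~\eqref{eq:expand} equals $(1-\eps)^{e(H)}+O(\sqrt\cD+|\eps|^{s-1})$, where the last term is absent for forests. So we may replace the product by $4^{-v(H)}$ at the cost of an error $O(\cD+\eps^{2s-2})$ in the average, or $O(\cD)$ for forests. Part (i) follows.

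In (ii), every non-empty $K$ other than the short cycle is covered by (a), (b), (d), or (c) with $j=m$. It remains to estimate $\Delta[u]$, the same argument applying to each $\sigma u$. Expanding $E=\eps+\Delta$ along the cycle and using (a) and (b), we get
\[
E[u]=\Delta[u]+\eps^s+O(\eps^{s-1}\sqrt\cD+\cD).
\]
Next, write $(\cdot)_+$ for the positive part. We have
\[
0\le E(x,y)-E'(x,y)\le E(x,y)\big((1-\eps/e_j(x))_++(1-\eps/e_i(y))_+\big).
\]
Insert this bound at one edge $xy$ of the cycle. For the first summand, bound the other edge at $y$ by $1$ and integrate out $y$. What remains is $(e_j(x)-\eps)_+=O(|h(x)|)$ times a path with $s-2$ edges starting at $x$. The second summand is symmetric. As in (d), this gives $E[u]-E'[u]=O(\cD+\eps^{2s-4})$. Therefore $\Delta[u]=\eps^{s-1}(f(u)-\eps)+O(\cD+\eps^{2s-4})$, which proves (ii).
\end{proof}

\begin{lemma}\label{l:gadget}
Given a closed walk $u$ of length $s\ge3$ and an integer $m>s$, one can compute a $4$-chromatic graph $H_u$ with a unique proper $4$-colouring up to $S_4$, such that one cycle of $H_u$ has length $s$ and is coloured according to $u$, while all other cycles have length at least $m$.
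\end{lemma}

\begin{proof}
Bollob\'as and Sauer~\cite{BS} proved that there are $4$-chromatic, uniquely $4$-colourable graphs of arbitrarily large girth. By exhaustive search, find such a graph $H$ of girth greater than $6s(m+4)$. Each vertex of $H$ has neighbours of all three other colours. So there is a walk with colours $1,2,3,4,1,2,\dots$, and its first $3s(m+4)$ steps form a shortest path. On this path we can pick $3s$ vertices of any prescribed colours at pairwise distance at least $m$.

Add a new cycle of length $s$. Join its $k$th vertex to three of the chosen vertices, whose colours are those different from the $k$th term of $u$, using each chosen vertex once. This determines the colours on the new cycle. Any other cycle either lies in $H$ or contains a path in $H$ between two chosen vertices.
\end{proof}

\section{The forcing graph}\label{s:force}

Throughout this section, $m\ge5$ is odd, the partition is max-cut, and constants depend only on $m$. Our goal is the following.

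\begin{proposition}\label{p:force}
One can compute a $3$-colourable graph $F_0$ of girth $m$ such that
\[
L(F_0)\ge\cD-C|\eps|^{m/2}
\]
whenever $|\eps|$ is sufficiently small.
\end{proposition}

\subsection{A global estimate}

\begin{lemma}\label{l:global}
We have $t(C_m,G)\ge t^*(C_m)+c\cD-C(\cV+|\eps|)$.
\end{lemma}

\begin{proof}
Let $U:=J-W$, $q:=1-p$ and $T_j:=\tr(WU^{j-1})$. Then $T_j\ge0$ and $T_2=0$. Write $U$ and $W$ in block form with respect to the constant functions and their orthogonal complement. The off-diagonal blocks have norm $\sqrt\cV$. So, if $\mu_1,\mu_2,\dots$ are the eigenvalues of the second diagonal block of $U$, then for $2\le j\le m+1$,
\begin{equation}\label{eq:Tj}
T_j=pq^{j-1}-\sum_i\mu_i^j+O(\cV),\qquad t(C_m,G)=p^m-\sum_i\mu_i^m+O(\cV).
\end{equation}
Consider the polynomial
\[
\psi(x):=c_1x^{m-1}-x^{m-2}+c_0x+(1-c_0-c_1),\qquad c_1:=\frac{m-2-c_0}{m-1}.
\]
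It is divisible by $(x-1)^2$. For $c_0=0$ the quotient is positive on $\mathbb R$, by the AM--GM inequality and $\psi''(1)>0$. So we can fix a small $c_0>0$ for which $c_1>0$ and $\psi\ge0$. Substituting~\eqref{eq:Tj} into $\sum_i\mu_i^2\psi(\mu_i/q)\ge0$ and using $\psi(1)=0$, we obtain
\[
q^{-m}T_m\ge c_0q^{-3}T_3+c_1q^{-m-1}T_{m+1}-C\cV .
\]
Since $t^*(C_m)=p^m-3(p/3)^m=p^m-pq^{m-1}+O(|\eps|)$, it follows that
\begin{equation}\label{eq:T3}
t(C_m,G)\ge t^*(C_m)+cT_3-C(\cV+|\eps|).
\end{equation}

Next we show that $\cB\le C\delta$, where $\delta:=T_3+\cV$. The averaging over cliques that we use comes from Lov\'asz and Simonovits~\cite{LS}; see also~\cite[Section~9.1]{LPS}. We may assume that $\delta$ is less than a small constant. For a vertex $x$, let $S_x:=\{y:U(x,y)=1\}$. Each of
\[
\int_{S_x\times S_x}W,\qquad\int_{S_x\times\overline{S_x}}U,\qquad\int W(x,y)\,|S_x\cap S_y|\,dy
\]
has average $T_3$ over $x$. By~\eqref{eq:pos}, there is a $4$-clique for which the first two quantities and $(d(x)-p)^2$ at each vertex, and $|S_x\cap S_y|$ at each edge, are all at most $C\delta$. Let $S$ be the complement of the union of its four sets $S_x$. Then $|S|\le1-4q+C\sqrt\delta\le1/8$, and
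\[
q|S|-\sqrt{|S|\cV}\le\int_S(1-d)\le|S|^2+C\delta .
\]
As $q>0.24$, this gives $|S|\le C\delta$. Thus some $4$-partition has $\cB\le C\delta$, and so does the max-cut partition.

Finally, let $\nu:=|\eps|+\max_i|a_i-1/4|$. On $A_i$ we have $d\le1-a_i+d_i$. Averaging this over a largest part shows that $\nu\le C(|\eps|+\cB+\sqrt\cV)$. For $x\in A_i$ we have $h_i(x)=d_i(x)+O(\nu)$, and $h_j(x)\le|\eps|$ for $j\ne i$. Since $\sum_jh_j=d-p$, we get
\begin{equation}\label{eq:hx}
|h(x)|\le C\big(d_i(x)+|d(x)-p|+\nu\big)\qquad(x\in A_i).
\end{equation}
Hence $\cD\le C(\cB+\cV+\eps^2)\le C(T_3+\cV+\eps^2)$, and the lemma follows from~\eqref{eq:T3}.
\end{proof}

\subsection{Odd cycles and theta graphs}
Odd cycles penalise edges inside the parts, but they favour an uneven distribution of the missing edges. We compensate with the graph $\Theta_k$, which consists of $k$ internally disjoint paths of length $m$ between two vertices. The point is that its gain is quadratic in $k$ while its loss is linear.

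\begin{lemma}\label{l:local}
Let $k\ge2$, and let $|\eps|$ be sufficiently small in terms of $m$ and $k$. Then there is a number $\cS\ge0$, depending on $G$, such that
\begin{align}
L(C_m)&\ge c\cD-C\big(\cS+\cV+|\eps|^{m/2}\big),\label{eq:cyc}\\
L(\Theta_k)&\ge ck^2\cS-Ck\cD-Ck^2\cV.\label{eq:theta}
\end{align}
The constants $c$ and $C$ do not depend on $k$.
\end{lemma}

\begin{proof}
Both $t(C_m,G)$ and $t^*(C_m)$ lie between positive constants. So it is enough to prove~\eqref{eq:cyc} with $t(C_m,G)-t^*(C_m)$ on the left.

\medskip\noindent\emph{Step 1: a first bound for $\Theta_k$.}
Put $b:=p/3$, $\alpha:=p^m+b^m$ and $\beta:=p^m-3b^m$. Let $\tau$ be the kernel of $W^m$, and let $X$ be the set of pairs from different parts. Then
\[
t(\Theta_k,G)=\int\tau(x,y)^k\,dx\,dy,\qquad t^*(\Theta_k)=\tfrac34\alpha^k+\tfrac14\beta^k.
\]
If $\cD$ is less than a small constant, then Lemma~\ref{l:exp}(i), applied to the path with $m$ edges, gives
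\begin{equation}\label{eq:tau}
|X|=\tfrac34+O(\cD),\qquad\int_X\tau=\tfrac34\alpha+O(\cD),\qquad\int_{\overline X}\tau=\tfrac14\beta+O(\cD).
\end{equation}
Jensen's inequality on $X$ and on $\overline X$ now gives $L(\Theta_k)\ge-Ck\cD$. For larger $\cD$ the same bound holds, because $t(\Theta_k,G)\ge(\int\tau)^k\ge c^k$ by~\eqref{eq:pos}.

Together with Lemma~\ref{l:global}, this proves the lemma with $\cS=0$ if $\cD\ge C'|\eps|$, where $C'$ is a large constant. From now on assume that $\cD<C'|\eps|$. We write $o(1)$ for quantities that tend to $0$ with $\eps$ when $m$ and $k$ are fixed. Let $\zeta:=c'/k$, where $c'=c'(m)>0$ will be chosen in Step~4, and define
\[
Z:=\{x:|h(x)|>\zeta\},\qquad\cS:=\int_{\overline Z}|h|^2.
\]
Then $a_j=1/4+o(1)$ and $|Z|\le\cD/\zeta^2=o(1)$.

\medskip\noindent\emph{Step 2: the vertices in $Z$.}
Let $x\in Z\cap A_i$ and $t:=d_i(x)$. We claim that
\begin{equation}\label{eq:point}
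4|h(x)|^2\le\tfrac32t+C(d(x)-p)^2.
\end{equation}
Since $|h(x)|>\zeta$ and $\nu=o(1)$, the bound~\eqref{eq:hx} gives $|h(x)|\le C(t+|d(x)-p|)$. This proves~\eqref{eq:point} if $|d(x)-p|\ge t/10$. Otherwise $t\ge c\zeta$, so any $o(1)$ term is $o(t)$, and $h_i(x)=t+o(t)$. By the max-cut property, $t\le d_j(x)\le a_j$ for $j\ne i$. So the three numbers $-h_j(x)$ lie between $-o(t)$ and $1/4-t+o(t)$, and their sum is at most $1.1t+o(t)$. Hence
\[
|h(x)|^2\le t^2+1.1t\big(\tfrac14-t\big)+o(t)\le\tfrac38t,
\]
which proves~\eqref{eq:point}.

Counting the edges inside the parts that meet $Z$ gives $2\sum_i\int_{Z\cap A_i}d_i\le\cB+|Z|^2$, and $|Z|^2=o(\cD)$. Integrating~\eqref{eq:point} over $Z$, we obtain
\[
4\|h\|^2\le\tfrac34\cB+4\cS+C\cV+o(\cD).
\]
Averaging the identity $h_i=d_i-\frac43p(a_i-\frac14)$ over $A_i$ shows that $|a_i-1/4|\le C(\cB+\|h\|)$. So $\cD\le C(\cB+\|h\|^2)$. The last two estimates imply
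\begin{equation}\label{eq:Bh}
\cB-4\|h\|^2\ge c\cD-C(\cS+\cV).
\end{equation}

\medskip\noindent\emph{Step 3: proof of~\eqref{eq:cyc}.}
Let $\Pi$ be the orthogonal projection onto the functions that are constant on each part, and put
\[
W_*:=\tfrac43pJ-b\Pi,\qquad R:=W-W_*.
\]
Then $W_*=\Pi W_*\Pi$ has non-zero eigenvalues $p,-b,-b,-b$. So $\tr W_*=0$ and $\tr W_*^m=t^*(C_m)$. Also $R\one_{A_j}=h_j$, whence
\[
\|R\Pi\|^2=(4+o(1))\|h\|^2,\qquad\|\Pi R\Pi\|\le C\int|h|\le C\big(\sqrt\cS+\sqrt{|Z|\cD}\big).
\]
As $\int E\le\frac34\eps+\cB$, we have $\|R\|^2\le C(|\eps|+\cD)\le C|\eps|$. Expand $\tr(W_*+R)^m$ and group the terms according to their cyclic runs of factors $R$.
\begin{itemize}
\item One run, of length $1$. We have $W_*^{m-1}=b^{m-1}\Pi+(p^{m-1}-b^{m-1})J$ and $\tr(JR)=0$. Also $\tr(\Pi R)=\tr(\Pi W)=(4+o(1))\cB$. These terms sum to $(m4^{2-m}+o(1))\cB$.
\item One run, of length $2$. The operator $W_*^{m-2}+b^{m-2}\Pi$ is positive semidefinite, so these terms sum to at least $-(m4^{2-m}+o(1))\cdot4\|h\|^2$.
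\item One run, of length between $3$ and $m-1$. Each term is $O(\|R\Pi\|^2\|R\|)=o(\cD)$.
\item At least two runs. For every $j\ge1$ we have $\|\Pi R^j\Pi\|\le C(\sqrt\cS+\sqrt{|Z|\cD}+\cD)$. So each term is $O(\cS)+o(\cD)$.
\item Finally, $|\tr R^m|\le\|R\|^m\le C|\eps|^{m/2}$.
\end{itemize}
Altogether,
\[
t(C_m,G)-t^*(C_m)\ge m4^{2-m}\big(\cB-4\|h\|^2\big)-C\cS-o(\cD)-C|\eps|^{m/2},
\]
and~\eqref{eq:cyc} follows from~\eqref{eq:Bh}.

\medskip\noindent\emph{Step 4: proof of~\eqref{eq:theta}.}
Let $r_j:=(W^m-W_*^m)\one_{A_j}$. The kernel of $W_*^m$ equals $\alpha$ on $X$. So, for $x\notin A_j$, the mean of $\tau(x,\cdot)$ over $A_j$ is $\alpha+r_j(x)/a_j$. The identity $W^m-W_*^m=\sum_sW^sRW_*^{m-1-s}$ shows that $|r_j(x)|\le C(|h(x)|+\int|h|)$. We choose $c'$ so that this is at most $\alpha a_j/k$ for all $x\notin Z$.

We have $(1+y)^k\ge1+ky$ for $y\ge-1$, and $(1+y)^k\ge1+ky+k^2y^2/6$ for $|y|\le1/k$. By Jensen's inequality over each $A_j$ and by~\eqref{eq:tau},
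\[
\int_X\tau(x,y)^k\,dx\,dy\ge\alpha^k\big(\tfrac34-Ck\cD+ck^2\Sigma\big),\qquad\text{where }\Sigma:=\sum_j\int_{\overline{A_j}\setminus Z}r_j^2.
\]
On $\overline X$ we use the bound from Step~1. Since $\beta\le\alpha$ and $k^2(\cD+\Sigma)=o(1)$, we get
\begin{equation}\label{eq:Sigma}
L(\Theta_k)\ge ck^2\Sigma-Ck\cD.
\end{equation}

It remains to compare $\Sigma$ with $\cS$. The function $\sum_jr_j=W^m\one-p^m$ has norm $O(\sqrt\cV)$, so
\[
\sum_j\|r_j\one_{\overline Z}\|^2\le C(\Sigma+\cV).
\]
Let $\Lambda(y):=(y^m+b^m)/(y+b)$. As $m$ is odd, this is a polynomial, and it is at least $b^{m-1}/2$ on $\mathbb R$. For $\xi:=\one_{A_j}-a_j$ we have $W_*\xi=-b\xi$ and $(W+b)\xi=h_j-a_j(d-p)$. Therefore
\[
r_j=(W^m+b^m)\xi+a_j(W^m\one-p^m),
\]
and this differs from $\Lambda(W)h_j$ by a function of norm $O(\sqrt\cV)$. The operator $\Lambda(W)$ is a multiple of the identity plus an operator with a bounded kernel. Hence $\one_{\overline Z}\,\Lambda(W)h_j$ and $\Lambda(W)(h_j\one_{\overline Z})$ differ by $O(\sqrt{|Z|\cD})$ in norm. The second of these functions has norm at least $c\|h_j\one_{\overline Z}\|$. Thus $\cS\le C(\Sigma+\cV+|Z|\cD)$. Since $k^2|Z|=o(1)$, inequality~\eqref{eq:theta} follows from~\eqref{eq:Sigma}.
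\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:force}]
Let $c$ and $C$ be as in Lemma~\ref{l:local}. Choose integers $B\ge(C+1)/c$, then $k\ge\max\{2,BC/c\}$, and then $M\ge2(BkC+Ck^2)$. Let $F_0$ be the disjoint union of $\Theta_k$, of $Bk$ copies of $C_m$, and of $M$ copies of $K_{1,2}$. We have $L(K_{1,2})=\log(1+\cV/p^2)\ge\cV/2$. Adding up the three estimates gives $L(F_0)\ge\cD-BkC|\eps|^{m/2}$.
\end{proof}

\section{From approximate to exact covers}\label{s:round}

Let $\ell$, $\cR$ and $u_0$ be as in Proposition~\ref{p:group}. Assume that $\eps>0$ and $\cD\le1/400$, and put
\[
\eta:=\sum_{u\in\cR}\big(1-\bar f(u)\big).
\]

\begin{lemma}\label{l:round}
Suppose that $u_0$ closes in every $\cR$-cover, that $\eta\le\eps^3$, and that $\eps$ is sufficiently small in terms of $\cR$. Then $\bar f(u_0)\ge1-\eps$.
\end{lemma}

\begin{proof}
We have $f(\sigma u)\ge1-24\eps^3$ for all $u\in\cR$ and $\sigma\in S_4$. Every pair of distinct colours $i,j$ is consecutive in some $\sigma u$. So the mean of $E'$ over $A_i\times A_j$ is at least $\eps(1-24\eps^3)$, while each row mean is at most $\eps$. This has two consequences. First, all but an $O(\eps^3)$-fraction of the rows have mean at least $\eps/2$. Second, the expected product of $E'$ along a properly coloured path with $j\le\ell+2$ edges lies between $\eps^j(1-O(\eps^3))$ and $\eps^j$.

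Let $r:=\log^2(1/\eps)$ and $n:=\lceil r/\eps\rceil$. Form a random $4$-partite graph $G'$ with $n$ vertices in each class, as follows. Assign to each vertex of the $i$th class an independent uniform point of $A_i$. Then join pairs from different classes independently, with probabilities given by $E'$. For a closed walk $u$ of length $s$, an \emph{open $u$-path} is a path $x_1\dots x_s$ in $G'$ whose vertices have the colours of $u$ and whose ends are not adjacent. For $s\le\ell+3$, a given sequence of distinct vertices with these colours is an open $u$-path with probability
\begin{equation}\label{eq:open}
\eps^{s-1}\big(1-f(u)-O(\eps^3)\big).
\end{equation}

Call $G'$ \emph{good} if every vertex has at least $r/4$ neighbours in each other class, and there is no open $u'$-path for any cyclic shift $u'$ of any $\sigma u$ with $u\in\cR$. By~\eqref{eq:open}, the first consequence above and Chernoff's bound, $G'$ is good with probability $1-O(r^\ell\eps^2)$. Also, the probability that some vertex has more than $4r$ neighbours in some class is at most $12ne^{-cr}$, which is smaller than any fixed power of $\eps$.

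Suppose that $G'$ is good. We claim that two vertices $x,x'$ of the same class $i$ that have a common neighbour $y$ have the same neighbourhood. Let $z\ne y$ be a neighbour of $x$, and let $j$ and $j'$ be the colours of $y$ and $z$. Each walk in $\cR$ has consecutive terms of the form $j,i,j$. Having odd length, it also has three consecutive distinct terms. So some cyclic shift of some $\sigma u$ begins with $j,i,j'$. Extend $y,x,z$ greedily to a path $y,x,z,\dots,x_\ell$ with these colours that avoids $x'$. This path is not open, so $x_\ell$ is adjacent to $y$. Then the path $z,\dots,x_\ell,y,x'$ is not open either, so $x'$ is adjacent to $z$. This proves the claim.

It follows that $G'$ is a blow-up of a cover, with each vertex replaced by at least $r/4>\ell$ twins. Any lift of $\sigma u$ to this cover, without its last step, is traced by a path in $G'$. That path is not open, so the cover is an $\cR$-cover. Permuting the labels of an $\cR$-cover gives another one, so every $\sigma u_0$ closes in it. Hence $G'$ has no open $\sigma u_0$-path.

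Put $s:=\ell+3$. By the above, the expected number of open $\sigma u_0$-paths is at most
\[
n(4r)^{s-1}\cdot O(r^\ell\eps^2)+n^s\cdot12ne^{-cr}=O(r^{s+\ell}\eps).
\]
There are at least $(n/2)^s$ sequences to which~\eqref{eq:open} applies. So $1-f(\sigma u_0)=O(r^\ell\eps^2)$, which is at most $\eps$ for small $\eps$.
\end{proof}

The next lemma is needed only for Theorem~\ref{th:strong}(iii).

\begin{lemma}\label{l:half}
If the distance from $1/\eps$ to the nearest integer is at least $1/4$, then $\eta\ge\eps/24$.
\end{lemma}

\begin{proof}
Give each part its uniform probability measure. Then $E'/\eps$ defines operators $Y_{ij}$ between the parts, with operator norm at most $1$ and squared Hilbert--Schmidt norm at most $1/\eps$. Let $u$ be a walk in the $S_4$-orbit of a member of $\cR$, with consecutive terms $j,i,j$. Then $f(u)/\eps=\tr(Y_{ji}Y_{ij}Y)$, where $Y$ is a product of such operators.

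Let $y_1,y_2,\ldots\in[0,1]$ be the eigenvalues of $Y_{ji}Y_{ij}$, and put $\delta:=2(1-f(u))/\eps$. By the Cauchy--Schwarz inequality,
\[
1/\eps-\delta\le f(u)^2/\eps\le\sum_ky_k^2\le\sum_ky_k\le1/\eps .
\]
Each $y_k$ is within $2y_k(1-y_k)$ of an integer. So $1/\eps$ is within $3\delta$ of an integer, and hence $1-f(u)\ge\eps/24$.
\end{proof}

\section{Proof of Theorem~\ref{th:strong}}\label{s:proof}

Apply Proposition~\ref{p:group} to obtain $\ell$, $\cR$ and $u_0$. Put $m:=2\ell+7$ and $\rho:=\eps/(1-\eps)$. Let $H$ be the disjoint union of the graphs $H_u$ from Lemma~\ref{l:gadget}, for $u\in\cR\cup\{u_0\}$.

Apply Lemma~\ref{l:exp} to each $H_u$ and take logarithms. Since $2\ell-4\ge\ell+3$, there are constants $c_0\le1/400$ and $C_0$ such that the following two statements hold for small $|\eps|$ and any partition. If $\eps>0$ and $\cD\le c_0$, then
\begin{equation}\label{eq:H}
\Big|L(H)+|\cR|\rho^{\ell-1}-\frac{\eps^{\ell-1}\eta}{(1-\eps)^\ell}-\eps^{\ell+2}\bar f(u_0)\Big|\le C_0\big(\cD+\eps^{\ell+3}\big).
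\end{equation}
In all cases,
\begin{equation}\label{eq:Hcrude}
L(H)\ge-C_0(\cD+\eps^2),
\end{equation}
where for $\cD>c_0$ we use~\eqref{eq:pos}.

Let $F$ be the disjoint union of $H$ and $\lceil C_0\rceil+1$ copies of the graph $F_0$ from Proposition~\ref{p:force}. Then $F$ has chromatic number $4$ and girth $\ell\ge g$. Define
\[
Q(\eps):=t(F,K_4)\,(1-\eps)^{e(F)}\Big(1-|\cR|\rho^{\ell-1}+\tfrac{47}{48}\eps^{\ell+2}\Big).
\]
As $e(F)\ge\ell$, this is a polynomial in $\eps$ with rational coefficients.

\subsection{The lower bounds}
We claim that there is a computable rational $\eps_0>0$ such that
\begin{equation}\label{eq:Q}
t(F,G)\ge Q(\eps)
\end{equation}
whenever $|\eps|\le\eps_0$ and at least one of the following holds:
\begin{itemize}
\item[(A)] $w$ is trivial in every finite quotient of $\Gamma$;
\item[(B)] $\eps>0$ and $1/\eps$ is at distance at least $1/4$ from the integers.
\end{itemize}

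Take a max-cut partition of $G$. By Proposition~\ref{p:force} and~\eqref{eq:Hcrude}, we have $L(F)\ge\cD-C\eps^2$. If $\eps\le0$, then $\cD\ge\cB\ge p-\frac34=\frac34|\eps|$. So $L(F)\ge0$ whenever $\eps\le0$ or $\cD>c_0$. This gives~\eqref{eq:Q} in these cases, because $\ell-1$ is even and so $Q(\eps)\le t^*(F)$ for small $|\eps|$.

Now let $\eps>0$ and $\cD\le c_0$. Since $m/2>\ell+3$, Proposition~\ref{p:force} and~\eqref{eq:H} give
\[
L(F)\ge-|\cR|\rho^{\ell-1}+\eps^{\ell+2}\big(\eta\eps^{-3}+\bar f(u_0)\big)-C\eps^{\ell+3}.
\]
In case (A), Proposition~\ref{p:group}(i) and Lemma~\ref{l:round} show that $\eta\eps^{-3}+\bar f(u_0)\ge1-\eps$. In case (B), the same inequality follows from Lemma~\ref{l:half}. As $\exp(x)\ge1+x$, we obtain~\eqref{eq:Q}.

Let $C_1$ be a positive integer with $Q\le C_1$ on $[-1/3,1]$, and define
\[
P(\lambda):=Q(\eps)-C_1(\eps/\eps_0)^{2\ell+4},\qquad\text{where }\eps=1-\tfrac43\lambda .
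\]
For $\lambda\in[0,1]$ we have $P(\lambda)\le Q(\eps)$, and $P(\lambda)\le0$ if $|\eps|\ge\eps_0$. So in case (A) inequality~\eqref{eq:main} holds for every graph, which proves (i). For large $N$, condition (B) holds throughout a neighbourhood of $\eps=1/(N+\frac12)$. At this point we therefore have $g_F\ge Q>P$, which proves (iii).

\subsection{The upper bound}
Suppose that $w$ is non-trivial in some finite quotient of $\Gamma$. Take the $\cR$-cover given by Proposition~\ref{p:group}(ii). Disjoint unions of copies of it are $\cR$-covers with $N$ sheets, for infinitely many $N$. Let $G$ be the complete $4$-partite graph on the classes of such a cover, with the edges of the cover removed.

With the classes as parts, we have $\eps=1/N$, $\cD=0$ and $E'=E$. Also $\eta=0$ and $f(u_0)=0$, so that $\bar f(u_0)\le23/24$. By Lemma~\ref{l:exp}(i), $L(F_0)=O(\eps^{m-1})$. Hence~\eqref{eq:H} gives
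\[
L(F)\le-|\cR|\rho^{\ell-1}+\tfrac{23}{24}\eps^{\ell+2}+O(\eps^{\ell+3}).
\]
The right side is $O(\eps^{\ell-1})$, and $2\ell-2\ge\ell+3$. Exponentiating, we get
\[
g_F(\lambda_N)\le t(F,G)\le P(\lambda_N)-t^*(F)\big(\tfrac1{48}\eps^{\ell+2}-O(\eps^{\ell+3})\big)<P(\lambda_N)
\]
for large $N$. This proves (ii) and completes the proof of Theorem~\ref{th:strong}.\qed

\section{Concluding remarks}\label{s:rem}

\subsection{Related work}
The proof in~\cite{HN} rests on Hilbert's tenth problem. Blekherman, Raymond and Wei~\cite{BRW} proved an analogous theorem for weighted graphs. Hatami and Norin~\cite{HN2} showed that regions defined by several homomorphism densities can have very irregular boundaries. Theorem~\ref{th:osc} shows that a failure of semialgebraicity away from density $1$ occurs already on the lower boundary for the pair $(K_2,F)$.

Several ingredients above have well-known relatives. Expansions like~\eqref{eq:expand} are the basis of the local approach to Sidorenko's inequality~\cite{Lo}. The sparse wreath product in Proposition~\ref{p:group} adapts the embedding method of B.~H.~Neumann and H.~Neumann~\cite{NN}. Finite covers are used in connection with Slobodsko\u{\i}'s theorem by Bridson and Wilton~\cite{BW}. Rewarding and penalising the fixed points of words in permutations is close in spirit to the subgroup tests of Bowen, Chapman, Lubotzky and Vidick~\cite{BCLV}.

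\subsection{Extensions}
Our graphs $F$ are disconnected and have chromatic number $4$. We have not treated connected graphs. The method does not reach graphs of chromatic number at most $3$, since the fundamental group of $K_3$ is cyclic.

For given $F$ and $\lambda$, the regularity lemma allows one to approximate $g_F(\lambda)$ to any accuracy, so Theorem~\ref{th:main} is a statement about exact inequalities. Our proof uses infinitely many densities, because the number of sheets must be unbounded. It does not settle whether the inequality $g_F(\lambda)\ge c$ is decidable for a single given pair of rationals $\lambda$ and $c$. Nor does it settle the case $P(\lambda)=\lambda^{e(F)}$.

\end{document}
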